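\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\G}{\mathsf G}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dm}{\,d\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Critical magnetic potentials and local data]{Unique determination of a matrix magnetic Schr\"odinger operator with critical coefficients from local boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

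\begin{abstract}
We study the operator $-(\na+iA)^2+q$, with complex matrix coefficients, on a bounded Lipschitz domain in $\R^n$. For $n=3$ and $n=4$ we prove that the Cauchy data on any nonempty open subset of the boundary determine $A\in L^n$ and $q\in W^{-1,n}$ up to gauge. Both spaces are scale-invariant, and the norms may be large. For $n\ge5$ we obtain the same result with the exponent $2n-4$ in place of $n$. Haberman's theorem treats scalar operators in three dimensions, with full data and with $A$ small in $W^{s,3}$, $s>0$.
\end{abstract}
\maketitle

\section{Local boundary data for Schr\"odinger systems}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected Lipschitz domain, and let
\[L_{A,q}u=-(\na+iA)^2u+qu\]
act on functions with values in $\C^N$. The components of $A$, and the potential $q$, are arbitrary complex $N\times N$ matrices. Throughout the paper
\[p=\max\{n,2n-4\},\]
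so that $p=n$ in dimensions three and four. We assume that $A\in L^p(\Omega)$ and that the entries of $q$ lie in the dual of $W^{1,p'}(\Omega)$. We abbreviate the latter condition as $q\in W^{-1,p}$; it holds if $q\in L^{p/2}$. The operator is defined by the bilinear form
\[Q_{A,q}(u,v)=\int_\Omega(\na+iA)u\cdot(\na-iA^t)v\,dx+\sum_{j,k}\langle q_{jk},u_kv_j\rangle .\]

Let $\Gamma\subset\pd\Omega$ be nonempty and open. Let $H^1_\Gamma$ be the closure in $H^1(\Omega)$ of the smooth functions which vanish near $\pd\Omega\setminus\Gamma$. The local Dirichlet--Neumann relation is
\[\Lambda^\Gamma_{A,q}=\bigl\{\bigl(u|_{\pd\Omega},\,Q_{A,q}(u,\cdot)|_{H^1_\Gamma}\bigr):u\in H^1_\Gamma,\ L_{A,q}u=0\bigr\}.\]
It cannot detect a change of frame which is trivial on $\Gamma$. Given two operators, a \emph{gauge} on an open set will mean a matrix function $\Psi$ such that $\Psi,\Psi^{-1}\in W^{1,s}_{\rm loc}$ for all $s<n$ and
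\begin{equation}\label{gauge}
\na\Psi=i(\Psi A_1-A_2\Psi),\qquad q_2\Psi=\Psi q_1 .
\end{equation}

\begin{theorem}\label{main}
Let $A_j\in L^p$ and $q_j\in W^{-1,p}$ for $j=1,2$. If $\Lambda^\Gamma_{A_1,q_1}=\Lambda^\Gamma_{A_2,q_2}$, then there is a gauge $\Psi$ on $\Omega$. It has the same regularity up to $\Gamma$, and $\Psi=I$ on $\Gamma$. In particular, if $N=1$, then $\curl A_1=\curl A_2$ and $q_1=q_2$ in $\Omega$.
\end{theorem}

Haberman \cite{H18} proved uniqueness for $n=3$ and $N=1$, with data on the whole boundary of a ball. His coefficients are supported in the interior, with $q\in W^{-1,3}$ and with $A$ small in $W^{s,3}$ for some $s>0$. Theorem~\ref{main} removes the smallness, the extra smoothness, the support condition and the need for full data. It also treats non-abelian potentials, and it reaches the critical exponent in dimension four. There it covers all $H^1$ connections, the natural class for the Yang--Mills energy.

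For scalar operators and full data, the method of Sylvester and Uhlmann \cite{SU} was extended to magnetic potentials in \cite{Sun,NSU}. Krupchyk and Uhlmann \cite{KU} treated bounded $A$ and $q$. Partial data on sets subject to geometric conditions were considered in \cite{DKSU,KS}. Smooth matrix potentials were recovered from full data by Eskin \cite{E}; see also \cite{Ce}. For conductivities and full data, the class $W^{1,n}$ was reached in \cite{H15} for $n=3,4$. Chen, Jiang, Liu and Tao \cite{CJLT2,CJLT3} have recently treated all dimensions, and even $W^{1,2}$.

Data on an arbitrary patch have only recently become accessible for $n\ge3$. The preprints \cite{O1,O2} recover a smooth metric, and a smooth unitary connection of rank two, from one patch. Smooth scalar magnetic operators are studied in \cite{L1}, and the local problem for potentials in \cite{CJLT1,L2}. We take our overall plan from \cite{O1}. Equality of the data produces a \emph{mixed Green kernel} $K(x,y)$, which solves one equation in $x$ and the other in $y$. One continues $K$ towards the diagonal and uses it to transfer solutions of one equation to solutions of the other.

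The difficulty is to control $K$ near the diagonal when the coefficients are critical. Carleman estimates with a fixed weight cannot absorb a gradient term in $L^n$ \cite{BKRS}. In unique continuation this is overcome by letting the weight depend on the solution \cite{W,KT}. Our weights are adapted to the coefficients instead. We measure the distance from $x$ to $y$ in a conformal metric whose curvature is negative, and large where the coefficients are large. The curvature enters with a good sign, as in the Pestov identity of tensor tomography \cite{PSU,PS}. Below the scale $|x-y|$ we add a sum of logarithmic potentials to the weight. In dimension four these use up all of the available convexity, and we create the missing room with the Stein--Tomas theorem.

For $n\ge5$ we fall short of the natural exponent $p=n$. At frequency $m$, our construction would need potentials of total mass $m^{(n-2)/2}$ for an $L^n$ coefficient, and we can only afford mass $O(m)$. We make no claim for $p<n$ in any dimension.

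Section~\ref{sharm} collects local properties of solutions. Sections~\ref{sweights} and~\ref{scarl} construct the weights and prove a Carleman estimate in one variable, which we use in Section~\ref{scont} to continue $K$ up to the diagonal. Section~\ref{smetric} constructs the metric, and Section~\ref{stwo} proves the main estimate. We bound the singularity of $K$ in Section~\ref{sdiag} and prove Theorem~\ref{main} in Section~\ref{sproof}.

\section{Approximation by harmonic functions}\label{sharm}

We write $B_\rho=B(0,\rho)$ and $2^*=2n/(n-2)$. The $L^2$ average of $u$ over $B(x,\sigma)$ is $[u]_{x,\sigma}$. The trace of a quadratic form $M$ on a two-dimensional plane $\Pi$ is $\tr_\Pi M$.

Until Section~\ref{sproof} we work locally, with two operators $L,L'$ of the form
\[Lu=-\Delta u+b\cdot\na u+\dv(cu),\qquad b,c\in L^p .\]
The operator $L_{A,q}$ has this form locally. Indeed $q+A^2=\dv f$ with $f\in L^p$, and $(\dv f)u=\dv(fu)-f\cdot\na u$. The class is preserved by transposition and by the Kelvin transform. Solutions are taken in $H^1_{\rm loc}$. For a solution $u$ and a cutoff $\chi$,
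\begin{equation}\label{cut}
L(\chi u)=-2\na\chi\cdot\na u+((b+c)\cdot\na\chi-\Delta\chi)u\in L^2 .
\end{equation}

After magnifying a small ball and truncating, we may assume that the coefficients are supported in a fixed large ball and that $\mathsf b=|b|+|c|+|b'|+|c'|$ has $L^p$ norm at most $\epsilon$. Here $\epsilon$ is as small as we please. Put
\[a_\sigma(x)=c_0\epsilon^{-1}\sup_{\rho>\sigma}\Bigl(\fint_{B(x,\rho)}\mathsf b^{5/2}\Bigr)^{2/5},\qquad a=a_0 .\]
For a suitable $c_0$ the maximal theorem gives $\|a\|_p+\|a\|_n\le1$. We have $a_\sigma\le a$ and $\sigma a_\sigma\ls1$. Moreover $a_\sigma(x)\sim a_{\sigma'}(x')$ whenever $\sigma\sim\sigma'\gs|x-x'|$.

\begin{lemma}\label{harm}
Let $1/t=1/n+1/10$.
\begin{enumerate}[(i)]
\item A solution on $B(x,2\sigma)$ belongs to $W^{1,t}(B(x,\sigma))$, with a scale-invariant bound in terms of its $L^1$ norm.
\item If $u\in H^1$ and $Lu\in L^2$ on $B(x,2\sigma)$, there is a harmonic $h$ on $B(x,\sigma)$ with
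\[[u-h]_{x,\sigma}+\sigma[\na(u-h)]_{x,\sigma}\ls\epsilon\sigma a_\sigma(x)[u]_{x,2\sigma}+\sigma^2[Lu]_{x,2\sigma}.\]
\item If $h$ is harmonic on $B(x,2\sigma)$, there is a solution $u$ on $B(x,\sigma)$ with $[u-h]_{x,\sigma}\ls\epsilon\sigma a_\sigma(x)[h]_{x,2\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Sobolev and Calder\'on--Zygmund inequalities, the operator $\mathsf Ru=\Delta^{-1}(b\cdot\na u+\dv cu)$ has norm $O(\epsilon)$ on $\dot W^{1,s}$ for $2\le s\le t$. So one Neumann series inverts $L$ on all of these spaces. Applying this to \eqref{cut} finitely many times gives (i) with the $L^2$ norm. The usual iteration of reverse H\"older inequalities then gives the $L^1$ norm.

Now truncate $b,c$ to $B(x,\sigma)$. On that ball,
\[\|\na\mathsf Ru\|_2\ls\|\mathsf b\|_{5/2}(\|\na u\|_t+\|u\|_{10}).\]
If $Lu=0$, (ii) follows with $h=u-\mathsf Ru$. In general, first subtract $L^{-1}(1_{B(x,2\sigma)}Lu)$. For (iii), solve $u=h+\mathsf Ru$.
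\end{proof}

By (i), restriction to a smaller ball maps $L^2$ solutions boundedly into $H^1$. Factoring through $n$ intermediate balls shows that it is a Hilbert--Schmidt operator on $L^2$ solutions, with a scale-invariant bound.

A \emph{kernel} on an open subset of $\R^n\times\R^n$ is a matrix function $K\in L^2_{\rm loc}$ whose columns solve $L$ in $x$ and whose rows solve $L'$ in $y$, after integration against any test function in the other variable. Our $L^2$ estimates for solutions extend to solutions with values in a Hilbert space, by expansion in an orthonormal basis. Hence they apply to kernels in each variable. In particular, kernels belong to $H^1_{\rm loc}$.

Let $\zeta\in C_c^\infty(B_1)$ be radial with integral one, and let $\sigma(x)>0$ satisfy $|\na\sigma|+\sigma|D^2\sigma|\le1/10$. The mollifier $Ju(x)=\int u(x+\sigma(x)y)\zeta(y)\,dy$ reproduces harmonic functions. So (ii) gives, at each point,
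\begin{equation}\label{smooth}
\sigma^2[\Delta Ju]_\sigma+[u-Ju]_\sigma+\sigma[\na(u-Ju)]_\sigma\ls\epsilon\sigma a_\sigma[u]_{C\sigma}+\sigma^2[Lu]_{C\sigma}.
\end{equation}
For a kernel put $\tilde K=J_xJ_yK$. We have $K-\tilde K=(1-J_x)K+J_x(1-J_y)K$, and the same with $x,y$ exchanged. Where $\sigma(x)\sim\sigma(y)$ it follows that
\begin{multline}\label{smooth2}
\sigma^2[\Delta_x\tilde K]_\sigma+\sigma^2[\Delta_y\tilde K]_\sigma+[K-\tilde K]_\sigma+\sigma[\na(K-\tilde K)]_\sigma\\
\ls\epsilon\sigma(a_\sigma(x)+a_\sigma(y))[K]_{C\sigma}.
\end{multline}
We may square these inequalities and integrate them against any weight which varies by a bounded factor at scale $\sigma$.

\section{Weights adapted to the coefficients}\label{sweights}

Fix $\gamma=1/(10np)$, and let $m$ be large. A \emph{cluster of frequency $m$} is a finite family of masses $c_i>0$, centers $|x_i|\ls1$ and radii $1/m\ls\rho_i\ls1$ such that
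\begin{equation}\label{cluster}
\sum_ic_i/D_i\ls m\quad\text{everywhere},\qquad D_i(x)=(\rho_i^2+|x-x_i|^2)^{1/2}.
\end{equation}
Its mass is $\mathsf m=\sum c_i$. We associate to it the functions
\begin{gather*}
g=\sum c_i\bigl(\log(\rho_i^\gamma+D_i^\gamma)+D_i\bigr),\\
\kappa=\sum c_i(\rho_i^\gamma D_i^{-2-\gamma}+D_i^{-1}),\qquad
\kappa^*=\sum c_i\rho_i^{-\gamma}D_i^{\gamma-2}.
\end{gather*}
On bounded sets, and for every plane $\Pi$, they satisfy
\begin{equation}\label{gprop}
\begin{gathered}
\tr_\Pi D^2g\gs\kappa,\qquad \kappa\ls\kappa^*\ls m^{2\gamma}\kappa,\qquad (\kappa^*)^2\ls m^2\kappa,\qquad |D^2g|^2\ls\kappa\kappa^*,\\
|\na g|\ls\min\{m,\kappa\},\qquad |D^3g|+|\na\kappa|+|\na\kappa^*|\ls m\kappa,\qquad |D^4g|\ls m^2\kappa,
\end{gathered}
\end{equation}
\begin{equation}\label{gmass}
|g|\ls\mathsf m\log m,\qquad |\na g|^2\ls m^\gamma\mathsf m\kappa,\qquad\kappa\ls m^2\mathsf m .
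\end{equation}
To prove the first inequality, note that $u=\log D_i$ satisfies $\tr_\Pi D^2u=2D_i^{-2}-2|\Pi\na u|^2$ and $|\na u|\le D_i^{-1}$. Hence $\tr_\Pi D^2F(u)\ge\min\{2F',F''\}D_i^{-2}$. The others follow from $|D^jg|\ls\sum c_iD_i^{-j}$, from \eqref{cluster} and from Cauchy--Schwarz. For example,
\[(\kappa^*)^2\le\kappa\sum c_i\rho_i^{-3\gamma}D_i^{3\gamma-2}\ls m\kappa\sum c_i/D_i .\]
At distance $\sim1$ from the centers, $g,\kappa$ and their derivatives are $O(\mathsf m)$.

We construct two kinds of clusters. Both lemmas will also be applied to the rescaled function $ra(x_0+rx)$, where $0<r\le1$. The first one is for balls which carry little of $a$.

\begin{lemma}\label{light}
Let $0<r\le1$ and $\delta=r^{n-p}\int_{B_2}a^p\le m^{-5\gamma}$. There is a cluster of mass $O(\delta m)$ such that
\[\int_{B_1}a_{1/m}^2V^2\ls\int_{B_2}\bigl(\kappa+mr^2+[a]_{0,2}^2\bigr)V^2+m^{-1}|\na V|^2 .\]
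\end{lemma}

\begin{proof}
For $x\in B_1$, let $\rho(x)$ be the least $\rho\ge1/m$ with $\|a\|_{L^n(B(x,\rho))}\ge m^{-1/2}$. If there is no such $\rho\le\min\{1,1/(mr)\}$, let $\rho(x)$ be this minimum and call the ball trivial. Besicovitch's theorem gives a subcover of $B_1$ with bounded overlap. The Sobolev--Poincar\'e inequality bounds the contribution of the trivial balls without using $\kappa$.

For the other balls $B^i$, of radii $\rho_i$, put $h_i=\|a\|_{L^n(B^i)}/\rho_i$. Then
\[\int_{B^i}a_{1/m}^2V^2\ls\int_{B^i}h_i^2V^2+m^{-1}|\na V|^2 .\]
This is Sobolev's inequality if $\rho_i>1/m$, and it follows from $a_{1/m}\ls h_i$ if $\rho_i=1/m$. We have $m^{-1/2}\le h_i\rho_i\le1$ and $r\rho_i\le1/m$. H\"older's inequality gives $m^{p-n}\sum(h_i\rho_i)^p\ls\delta$. Either $p=n=3$, or $p-n=(p-4)/2\ge0$. In both cases
\[\sum(h_i\rho_i)^4\ls\delta,\qquad\text{and so}\qquad\sum(h_i\rho_i)^2\ls\delta m .\]

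For each dyadic $h$, cover the balls with $h\le h_i<2h$ by dyadic cubes with sides $\ell\in[1/m,1]$, so as to minimize $C_h=\sum\ell^2$. Give each cube the radius $\ell$ and the mass $h^2\ell^2$. Then $\kappa\gs h_i^2$ on $B^i$. Comparison with the obvious cover gives $\sum_hh^2C_h\ls\delta m$ and $h^4C_h\ls\delta m^2$. By minimality, the cubes of level $h$ inside a ball of radius $d$ satisfy $\sum\ell^2\ls\min\{d^2,C_h\}$. Summing over dyadic $d$, level $h$ contributes $O(h^2C_h^{1/2})=O(\delta^{1/2}m)$ to \eqref{cluster}. There are $O(\log m)$ levels, so \eqref{cluster} holds.
\end{proof}

The second lemma uses the equation. We need the Stein--Tomas theorem \cite{T,St} for the sphere in $\R^{n-1}$, namely $\|\widehat{f\,d\sigma}\|_{L^{2^*}(\R^{n-1})}\ls\|f\|_{L^2(S^{n-2})}$. Let $|k|\sim m$, and let $\hat v$ be supported within $\mu\ls m$ of $\{\xi\perp k,\ |\xi|=|k|\}$. As in \cite{H15}, that theorem and Bernstein's inequality in the direction $k$ give
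\[\|v\|_{2^*}\ls\mu(m/\mu)^{1/2-1/n}\|v\|_2 .\]
The symbol of $e^{k\cdot x}\Delta e^{-k\cdot x}$ has size $m\mu$ at distance $\mu\ls m$ from this set, and it is elliptic farther away. We sum over dyadic $\mu\ge1/\ell$, localize with Caccioppoli's inequality, and interpolate with $L^2$. For a ball $B$ of radius $\ell\gs1/m$ this gives
\begin{multline}\label{strich}
\|ae^{k\cdot x}u\|_{L^2(B)}\ls\Bigl(\ell^{p-n}(m\ell)^{\frac{n-2}2}\int_Ba^p\Bigr)^{1/p}\\
\times\bigl(\ell^{-1}\|e^{k\cdot x}u\|_{L^2(2B)}+m^{-1}\|e^{k\cdot x}\Delta u\|_{L^2(2B)}\bigr).
\end{multline}
If $\ell\le m^{-1/2}$, then $\ell\le(m\ell)^{-1}$, and the first factor is $\ls(m\ell\int_Ba^p)^{1/p}$.

\begin{lemma}\label{heavy}
There is a cluster of mass $O(m^{2/3})$ with the following property. Let $c_i,D_i,\kappa$ belong to any cluster containing it. Suppose that
\[|\na\phi|\sim m,\qquad|D^2\phi|\ls m^{1+\gamma}+\sum c_iD_i^{-2}\]
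within distance $m^{-1/2}$ of $B_2\cap\supp u$. Then
\[\int_{B_1}a^2e^{2\phi}|u|^2\ls\int_{B_2}e^{2\phi}\bigl((\kappa+m^{1-5\gamma})|u|^2+m^{-2}|\Delta u|^2\bigr).\]
\end{lemma}

\begin{proof}
Define $\rho(x)\ge1/m$ by $(m\rho)^{1+1/n}\int_{B(x,\rho)}a^p=1$. Among the balls $B(x,\rho(x))$ with $x\in B_1$ and $\rho(x)\le m^{-1/2}$, choose a maximal disjoint family, treating the dyadic sizes in increasing order. Give each ball mass one. There are $O(\nu^{1+1/n})$ balls with radius $\sim\nu/m$, so the total mass is $O(m^{2/3})$. Being disjoint, these balls contribute $O((m/\nu)\nu^{(1+1/n)(1-1/n)})$ to \eqref{cluster}. This is summable over dyadic $\nu$, so we have a cluster. By construction, each $x\in B_1$ with $\rho(x)\le m^{-1/2}$ has $D_i(x)\le4\rho(x)$ for one of the chosen balls.

Now use the larger cluster to define
\[\Xi(x,\ell)=\sum c_i\min\{1,\ell/D_i(x)\}^2 .\]
Let $\ell(x)$ be the least $\ell\ge1/m$ with $(m\ell)^\gamma\Xi(x,\ell)\ge1$, capped at $\ell_0=m^{-(1+\gamma)/2}$. This function is $1$-Lipschitz. Hence $B_1$ has a cover by balls $B=B(x,\ell(x)/4)$, $x\in B_1$, whose doubles have bounded overlap. Fix one which meets $\supp u$, and put $\nu=m\ell(x)$.

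We have $\Xi\ls\nu^{-\gamma}$; when $\nu=1$ this follows from \eqref{cluster}. On $2B$, the distance from $\phi$ to an affine function is bounded by a constant times
\[\sup_{x'\in2B}\int_{2B}|x'-y|^{2-n}|D^2\phi(y)|\,dy\ls1+\Xi\log(2\nu)\ls1 .\]
The oscillation of $\phi$ on $2B$ is comparable to $\nu$, so we can take the slope to be comparable to $m$. Also $\ell(x)\le4\rho(x)$, so $\int_Ba^p\ls\nu^{-1-1/n}$. Therefore \eqref{strich} gives
\[\int_Ba^2e^{2\phi}|u|^2\ls\nu^{-20\gamma}\int_{2B}e^{2\phi}(\ell^{-2}|u|^2+m^{-2}|\Delta u|^2).\]
If $\ell=\ell_0$, then $\nu^{-20\gamma}\ell^{-2}\le m^{1-5\gamma}$. Otherwise $\Xi\ge\nu^{-\gamma}$. By \eqref{cluster}, the terms with $D_i\ge C\nu^3/m$ account for less than half of $\Xi$. The remaining terms have $(D_i+\ell)/\rho_i\ls\nu^3$, and they give $\kappa\gs\nu^{-4\gamma}\ell^{-2}$ on $2B$. Summing over the cover proves the lemma.
\end{proof}

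\section{A Carleman estimate}\label{scarl}

Let $\G$ be a real quadratic form on covectors, and let $d\mathfrak m$ be a smooth positive measure. Define $\Box$ by $\int\Box u\,\bar v\dm=-\int\G(du,d\bar v)\dm$. Normalize the Poisson bracket by $\{\xi_j,x_j\}=1$, and put $\B_\phi=\{\G,\{\G,\phi\}\}$. We evaluate quadratic forms on complex covectors in the Hermitian sense. The antisymmetric part of $\Box_\phi=e^\phi\Box e^{-\phi}$ is $-\mathsf A$, where $\mathsf Av=2\G(d\phi,dv)+(\Box\phi)v$. The usual integration by parts gives
\begin{equation}\label{comm}
\|\Box_\phi v\|^2\ge\|\mathsf Av\|^2+\int\B_\phi(dv)+(\B_\phi(d\phi)-\Box^2\phi)|v|^2\dm
\end{equation}
for compactly supported $v$. For the Laplacian, $\B_\phi=4D^2\phi$.

Since our Hessians may be much larger than their traces on planes, we need a G\aa rding inequality with two weights.

\begin{lemma}\label{garding}
On an open subset of a Euclidean space, let $\tau=|\na\phi|>0$ and $0<k\ls k^*$. Suppose that $\tr_\Pi M\ge k$ for all planes containing $\na\phi$, that $|M|^2\ls kk^*$, and that
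\[|\na M|+|\na k|+|\na k^*|\le\epsilon_1\tau k,\qquad k^*|D^2\phi|\le\epsilon_1\tau^2k\]
with $\epsilon_1$ small. Then, for compactly supported $v$,
\[\int M(\na v)+M(\na\phi)|v|^2\ge\frac14\int k(|\na v|^2+\tau^2|v|^2)-C\int\frac{(k^*)^2}{k\tau^2}|\Delta_\phi v|^2 .\]
\end{lemma}

\begin{proof}
Call the two integrals on the right $E$ and $F$, and put $e=\na\phi/\tau$. Multiply
\[\Delta_\phi v=\Delta v+\tau^2v-2\tau\pd_ev-(\Delta\phi)v\]
by $\alpha\bar v$, where $\alpha$ is $k$ or $M(e)$, and also by $k^*\tau^{-1}\pd_e\bar v$. Taking real parts and integrating by parts, we get
\[\Bigl|\int\alpha(|\na v|^2-\tau^2|v|^2)\Bigr|+\int k^*|\pd_ev|^2\ls\epsilon_1E+\sqrt{EF}.\]
The lemma follows, because the trace condition gives
\[M(\na v)+M(\na\phi)|v|^2\ge k|\na v|^2-M(e)(|\na v|^2-\tau^2|v|^2)-C|M||\na v||\pd_ev| .\qedhere\]
\end{proof}

Call a smooth real function $\beta$ \emph{admissible} at a point if $\na\beta\ne0$ there and $\tr_\Pi D^2\beta>0$ for every plane containing $\na\beta$. A conformal change of the metric alters $D^2\beta$ by a form with zero trace on these planes. So admissibility is invariant under M\"obius maps.

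\begin{lemma}\label{carl}
Let $\beta$ be admissible at $0$, with $\beta(0)=0$. Then, as $m\to\infty$,
\begin{equation}\label{carl1}
\|e^{m\beta}u\|_{H^1}\le e^{o(m)}\|e^{m\beta}Lu\|_2
\end{equation}
for $u\in H^1$ supported in a small fixed ball about $0$. Consequently, if $u_m$ are solutions on a ball about $0$ with $\|e^{m\beta}u_m\|_2\le e^{o(m)}$, then $\|u_m\|_2\le e^{-cm}$ on a smaller ball for large $m$.
\end{lemma}

\begin{proof}
Rescale so that $\beta$ is admissible on $\overline{B_3}$. Take the cluster of Lemma~\ref{heavy} with frequency $m/R$, where $R$ is a large constant, and put $\phi=m\beta+g$. By \eqref{gprop}, Lemma~\ref{garding} applies with $M=D^2\phi$, $k\sim m+\kappa$ and $k^*=m+\kappa^*$. Moreover $|\Delta^2\phi|\ls R^{-2}m^2k$. So \eqref{comm} and Lemma~\ref{heavy} give
\[\int(m+\kappa)(|\na v|^2+m^2|v|^2)+m^2\|av\|_2^2\ls\|\Delta_\phi v\|_2^2 .\]
Take $v=e^\phi Ju$ with $\sigma=1/m$, and put $I=m\|e^\phi a_\sigma u\|_2$. By \eqref{smooth},
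\[\|\Delta_\phi v\|_2+m^2\|e^\phi(u-Ju)\|_2+m\|e^\phi\na(u-Ju)\|_2\ls\epsilon I+\|e^\phi Lu\|_2 .\]
Since $a_\sigma\ls\min\{a,m\}$, the left side controls $I$. On a small ball $\epsilon$ is small, and we absorb $\epsilon I$. As $g=o(m)$, this proves \eqref{carl1}.

For the consequence, apply \eqref{carl1} to $\chi u_m$ with the weight $\beta-c|x|^2$. By \eqref{cut}, and by Lemma~\ref{harm} at scale $1/m$, the right side is exponentially small.
\end{proof}

The function $1/|x|$ is admissible away from $0$. Taking $u_m=u$, we see that a solution which vanishes on a ball vanishes near its boundary. Thus solutions and kernels have the unique continuation property on connected open sets.

\section{Continuation of kernels}\label{scont}

The next lemma is a theorem of Hartogs type. For smooth coefficients, compare \cite{Z,O1}.

\begin{lemma}\label{ext}
Let $\alpha,\beta$ be admissible at $x_0,y_0$ respectively, with $\alpha(x_0)+\beta(y_0)=0$. A kernel on the set $\{\alpha(x)+\beta(y)>0\}$ near $(x_0,y_0)$ extends to a neighborhood of that point.
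\end{lemma}

\begin{proof}
We may assume that $x_0=y_0=0$ and that both functions vanish there. Choose $c,\rho>0$ so that \eqref{carl1} holds for $L'$ and $\tilde\beta=\beta-c|y|^2$ on $B_{2\rho}$. Extend the map $L'u\mapsto u$ by zero on the weighted orthogonal complement of its domain. This gives linear maps $P_m$ with $\|e^{m\tilde\beta}P_mf\|_{H^1}\le e^{o(m)}\|e^{m\tilde\beta}f\|_2$. They will act on rows.

Let $\chi\in C_c^\infty(B_{2\rho})$ equal one on $B_\rho$, and put $\delta=c\rho^2/3$. For $x$ in a ball on which $|\alpha|<\delta/2$, define
\[K_m(x,\cdot)=P_m\bigl(1_{\{\beta>\delta\}}L'(\chi K(x,\cdot))\bigr).\]
This solves $L$ in $x$. Let $0<\delta'<\delta/4$. Let $\chi'(x,y)$ be a cutoff which vanishes where $\alpha+\beta\le\delta'$ and equals one where $\alpha+\beta\ge2\delta'$. Then $\chi'\chi K-K_m=P_mf$, where $f\in L^2$ is independent of $m$ and is supported in $\{\alpha+\tilde\beta\le2\delta'\}$. Therefore
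\[\|e^{m(\alpha+\tilde\beta)}(\chi'\chi K-K_m)\|_{L^2_xH^1_y}\le e^{2\delta'm+o(m)} .\]
Since $\delta'$ is arbitrary, $K_m\to K$ where $\alpha+\tilde\beta>0$, and the same norm of $K_{m+1}-K_m$ is at most $e^{o(m)}$.

Apply Lemma~\ref{carl} in $x$ to the $H^1$-valued solutions $e^{m\tilde\beta}(K_{m+1}-K_m)$. It follows that $K_m$ converges in $L^2_xH^1_y$ near the origin. The limit solves $L$ in $x$. Near $y=0$, it solves $L'$ for an open set of $x$, and hence for all $x$ by unique continuation.
\end{proof}

Say that an open set in $\R^{2n}$ is \emph{split} at a boundary point if it locally contains a set $\{\alpha+\beta>0\}$ as in Lemma~\ref{ext}. Here is a criterion. Suppose that, after a M\"obius map, the complement is given locally by
\begin{equation}\label{split}
|x-y|^2\le r_1(x)r_2(y),\qquad r_1(x_0)=r_2(y_0)=|x_0-y_0| .
\end{equation}
Put $e=(x_0-y_0)/|x_0-y_0|$, $\alpha=e\cdot x-r_1/2$ and $\beta=-e\cdot y-r_2/2$. Then $\alpha+\beta\le0$ on the complement. So the set is split if $\na\alpha,\na\beta\ne0$ and $\tr_\Pi D^2r_j<0$ for all planes.

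\begin{lemma}\label{sweep}
Let $C$ be a compact subset of an open set $O\subset\R^n$. For $x\in O$ and $0\le t\le1$, let $D_x^t$ be connected open sets which increase with $t$. Suppose that their boundaries are compact hypersurfaces depending smoothly on $(x,t)$, and that $D^t=\{(x,y):y\in D^t_x\}$ is split at all boundary points over $C$. If a kernel on $D^0$ extends to $D^1$ over $O\setminus C$, then it extends to $D^1$.
\end{lemma}

\begin{proof}
Extensions are unique because the fibers are connected. Hence the set of $t$ for which the kernel extends to $D^t$ is a closed interval. At its endpoint, the extensions from Lemma~\ref{ext} patch together on a collar of the compact part of $\pd D^t$ lying over $C$. So the endpoint is $1$.
\end{proof}

Fix a smooth increasing convex function $F$ which equals $-10\log|t|$ for $t\le-1$, is affine for $t\ge0$, and satisfies $F'(t)\le10/|t|$ for $t<0$. For $\lambda\ge1$ put $f_\lambda(t)=10\log\lambda+F(\lambda t)$. On bounded intervals,
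\begin{equation}\label{flam}
-C\le f_\lambda\ls\lambda,\qquad|f_\lambda^{(j)}|\ls e^{jf_\lambda/10},\qquad0\le\pd_\lambda f_\lambda\ls1,\qquad|\pd_\lambda f_\lambda'|\ls1 .
\end{equation}
Also $f_\lambda(t)$ is independent of $\lambda$ for $t\le-1/\lambda$, and $f_\lambda(t)\ge\lambda t$ for $t\ge0$.

From now on $\Sigma$ is a closed ball in $\{x_n\le0\}$ which contains $0$.

\begin{lemma}\label{cont}
Let $B$ be a small ball centered at $0$, and let $W=B\setminus\Sigma$. Let $K$ be a kernel on $(W\times B)\cup(B\times W)$, off the diagonal. Then $K|_{W\times B}$ extends to a kernel on $B'\times B'$, off the diagonal, for a smaller ball $B'$ centered at $0$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{sweep} in three ways.

First, let $Y$ be the set of $y\in B\setminus\{0\}$ such that $K|_{W\times B}$ extends near $(0,y)$. It is open and contains $W$. Suppose that $\overline{B(y_1,\rho)}\subset Y$ and $\overline{B(y_1,\rho')}\subset B\setminus\{0\}$. Take a very small ball $B(x_1,\rho_1)\subset W$ tangent to $\Sigma$ at $0$, and take $\rho_2<\rho_1$. Let $O=\{\rho_2<|x-x_1|<3\rho_1\}$ and $C=\{\rho_1\le|x-x_1|\le2\rho_1\}$. Let $D^t_x$ be the ball
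\[\frac1{|y-y_1|}>\frac1{\rho'}+\frac{2\rho_1}\rho\Bigl(\frac1{\rho_2}-\frac1{|x-x_1|}\Bigr)+\frac{1-t}\rho .\]
These sets are visibly split. Over $O\setminus C$ we have either $x\in W$ or $D_x^1\subset B(y_1,\rho)$. Letting $\rho_2\to\rho_1$ gives $B(y_1,\rho')\subset Y$. Thus $Y=B\setminus\{0\}$. The same statement holds with $x$ and $y$ exchanged.

In particular, for small $R$ and much smaller $\delta$, the kernel extends to $B_{3\delta}\times\{R<|y|<3R\}$. Let $\chi(y)\in C_c^\infty(B_{3R})$ equal one on $B_{2R}$. Replace $K$ by $\chi K-L'^{-1}([L',\chi]K)$. Near the origin this changes $K$ by a kernel with no singularity. For $x\in B_{3\delta}$, the new kernel is defined for all $y\ne x$ outside $\Sigma\cap\overline{B_R}$. For $x\in\Sigma$ with $\delta\le|x|\le2\delta$, it also extends across a fixed neighborhood of $y=0$. So there is $C_1$ such that, for these $x$ and all small $h>0$, it is defined outside the ball
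\[|x-y|^2\le C_1(h-x_n)(h-y_n).\]

Second, take $O=B_{2\delta}\cap\{x_n<h/2\}$ and $C=\Sigma\cap\overline{B_\delta}$. Use the complements of the balls
\[|x-y|^2\le C_2\bigl(|x-he_n|/4\delta\bigr)^t(h-x_n)(h-y_n).\]
With $t=0$, decrease $C_2$ from a large value depending on $h$ to $2C_1$. Then increase $t$ to a small $t_0\le1/2$, depending only on $C_1$. To check the criterion \eqref{split}, map $\{x_n<h\}$ to the unit ball so that $x_0=-y_0$. For $t=0$, both $r_j$ are the same positive multiple of $1-|x|^2$, and the criterion holds. In the second stage $|x_0|$ stays away from $1$. There $r_1$ is multiplied by a function which is $1+O(t)$ in $C^2$, because $\log|x-he_n|$ has bounded derivatives in the hyperbolic metric. So the criterion still holds.

Dilate by $1/h$. We have shown that, for $x\in\Sigma\cap\{x_n\ge-3\}$, the kernel is defined for $|x-y|>o(1)$ as $h\to0$.

Third, in these coordinates let $r=r_0\exp(-f_\lambda(x_n+1)-e^{x_n})$, where $r_0$ is a small absolute constant. Use the complements of the sets
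\[\{y\in B(x,1):|x-y|^2\le r(x)r(y)\}.\]
Take $C=\Sigma\cap\{x_n\ge-2\}$, and let $O$ be a small neighborhood of $C$. For small $h$ we can start at $\lambda=1$, and we increase $\lambda$. Over $\Sigma\setminus C$ the kernel is known at all times, since $r$ stays bounded below there. For $x_n>-1$ the sets shrink to $\{x\}$, as required.

It remains to check the splitting. A M\"obius map preserves the relation $|x-y|^2\le r(x)r(y)$ if we transform $r$ so as to preserve the metric $r^{-2}dx^2$. With $\psi=\log r$, the sectional curvatures of this metric are
\[r^2(\tr_\Pi D^2\psi-|\Pi^\perp\na\psi|^2)\le-cr^2 .\]
Put $\tau=r(x_0)$, and dilate so that $r(x_0)=1$. By \eqref{flam}, $|D^j\psi|\ls\tau^{9j/10}$ on $B(x_0,10)$. A special conformal map with parameter $O(\tau^{9/10})$ makes $\na r(x_0)=0$ and preserves these bounds. Now $\tr_\Pi D^2r(x_0)$ equals the curvature. Hence $\tr_\Pi D^2r\le-c\tau^2+O(\tau^{27/10})<0$ on $B(x_0,5)$, and $\na r$ is small there. So \eqref{split} applies, with $r_1,r_2$ constant multiples of $r$.
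\end{proof}

\section{A negatively curved metric}\label{smetric}

We now adapt the radius $r$ to the coefficients. For each dyadic $h$, consider the maximal dyadic cubes $Q$ of side $\ell_Q\le1$ on which the $L^2$ average of $a$ exceeds $h$. Let $\mu$ be the measure on pairs $(x',\ell)$, with $x'$ restricted to a fixed large ball, given by
\[\mu=c_1\Bigl(a^p\,dx'\otimes\delta_0+\sum_h\sum_Qh^p|Q|\,\delta_{(x_Q,\ell_Q)}\Bigr).\]
By the maximal theorem, its total mass $|\mu|$ is $O(c_1)$. We take $c_1$ and $r_0$ to be small absolute constants. Fix $0<d_0<1$, and put
\[\psi_0=\log r_0-|x|^2-f_\lambda(x_n+d_0).\]
Write $t=\ell+r$ and $d=(t^2+|x-x'|^2)^{1/2}$. Define $r=e^\psi$ and $w$ on $B_3$ by
\begin{equation}\label{rdef}
\psi+\int\log(t+d)\,d\mu=\psi_0,\qquad w^3=r^2\Bigl(1+\int\frac t{d^3}\,d\mu\Bigr).
\end{equation}
The derivative of the left side of the first equation with respect to $\psi$ is $1+\int(r/d)\,d\mu\in[1,2]$. So $\psi$ is well defined and smooth. We have $e^{\psi_0}\ls r\le e^{\psi_0/2}$, and $w^3\le r^2+|\mu|$ is small.

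\begin{lemma}\label{metric}
Uniformly in $\lambda$, for $j\ge1$ and all planes $\Pi$,
\begin{gather*}
r^j|D^j\psi|\ls w^{\min\{j,3\}},\qquad r|\na w|\ls w,\qquad-r^2\tr_\Pi D^2\psi\ge w^3/8,\\
0\le-\pd_\lambda\psi\ls1,\qquad r|\na\pd_\lambda\psi|\ls w^{3/2}.
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{flam}, $r^j|D^j\psi_0|\ls r^{4j/5}\le w^{\min\{j,3\}}$. H\"older's inequality gives $\int(r/d)^jd\mu\ls w^{\min\{j,3\}}$. The derivatives of order $j$ of $\log(t+d)$ in $(x,t)$ are $O(d^{-j})$. Implicit differentiation of \eqref{rdef} and induction now give all of the bounds except the one for the trace.

For the trace, use
\[\tr_\Pi D_x^2\log(t+d)\ge t/d^3,\qquad\pd_t\log(t+d)=1/d .\]
With $\nu=|x-x'|\,|\Pi\na\psi|$, two differentiations give
\[-\Bigl(1+\int\frac rd\,d\mu\Bigr)\tr_\Pi D^2\psi\ge4+\int\frac{t-r+r(1-\nu)^2}{d^3}\,d\mu .\]
The integrand is at least $t/2d^3$ if $d|\na\psi|\le1/4$. Otherwise it is at least $t/d^3-64r|\na\psi|^3$. The last term can be absorbed, since $r^3|\na\psi|^3\ls w^3$ and $|\mu|$ is small.
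\end{proof}

The first part of $\mu$ ensures that
\begin{equation}\label{cellmass}
c_1\int_{B(x,2r(x))}a^p\ls w(x)^3 .
\end{equation}
The second part controls $a$ at scales larger than $r$, for all frequencies at once.

\begin{lemma}\label{large}
For real $V$ supported in $B_2$ and all $m\ge1$,
\[\int[a]^2_{x,10r(x)}V^2\,dx\ls_{c_1}\int mw^3r^{-2}V^2+m^{-1}|\na V|^2\,dx .\]
\end{lemma}

\begin{proof}
For $f\ge0$ let $M_1f(x)=\sup_\rho\rho\fint_{B(x,\rho)}f$. We use the weighted Meyers--Ziemer inequality $\int fV^2\ls\int|\na(V^2)|M_1f$; see \cite{MZ}. To prove it, cover a superlevel set $E$ of $V^2$ by balls $5B$, where the balls $B$ are disjoint and half filled by $E$. The relative isoperimetric inequality gives $\int_{5B}f\ls\int_{B\cap\pd E}M_1f$. Then apply the coarea formula.

For $f=1_{B_2}[a]^2_{x,10r(x)}$ we have $M_1f(x)\ls\sup_{\rho\ge r(x)}\rho[a]^2_{x,\rho}$. So it suffices to show that $h^4\rho^2\ls w^3/r^2$ when $h\sim[a]_{x,\rho}$ and $\rho\ge r$. Since $h\rho\ls1$, we may assume that $\rho\le1$. Our choice of $p$ gives $h^4\rho^2\ls1+h^p\rho^{n-2}$. The ball $B(x,\rho)$ meets one of the cubes $Q$ of level comparable to $h$, with $\ell_Q\gs\rho$. That cube contributes $\gs c_1h^p\ell_Q^{n-2}$ to $w^3/r^2$.
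\end{proof}

\section{A Carleman estimate in two variables}\label{stwo}

We use the coordinates
\[x=X+r(X)z,\qquad y=X-r(X)z,\qquad s=|z|^2/2,\]
on the region where $|X|\le3/2$ and $1/4\le s\le5$. The measure is $d\mathfrak m=r^{-n}dX\,dz$. The functions $r$, $w$ and $\omega=\na r$ are evaluated at $X$; the values of $r$ and $w$ at $x$ and $y$ are comparable. Write $\pd=\na_z$, and define
\[H_j=r\pd_{X_j}+(\omega\cdot z)\pd_j-z_j\,\omega\cdot\pd,\qquad\mathsf N_{jk}=(\omega\cdot z)\delta_{jk}+\omega_jz_k-z_j\omega_k .\]
The $H_j$ are the horizontal vector fields of the metric $r^{-2}dX^2$. They satisfy $H_js=0$ and $\dv_{\mathfrak m}H_j=(1-n)\omega_j$. The family $\D=(H,\pd)$ is comparable to $r\na_{x,y}$, and $H-\mathsf N\pd$ is $r\na_X$ taken at fixed $Z=rz$.

\begin{lemma}\label{kato}
Let $v$ have compact support. Define $V\ge0$ by letting $V^2dx$ be the image of the measure $r(x)^2|v|^2d\mathfrak m$ under the projection to $x$. Then
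\[\int|\na V|^2dx\ls\int|Hv|^2+w^3|v|^2\dm .\]
The same holds with $y$ in place of $x$.
\end{lemma}

\begin{proof}
The fields $\tilde H=r^{-1}(I+\mathsf N)^{-1}H$ satisfy $\tilde H_jx_k=\delta_{jk}$ and $\dv_{\mathfrak m}\tilde H_j=-n\pd_{x_j}\psi(x)+O(w^2/r)$. Write $V=r(x)^{1-n/2}F$. Integration by parts and Cauchy--Schwarz on the fibers give
\[\int r^{2-n}|\na F|^2dx\ls\int|Hv|^2+w^4|v|^2\dm .\]
The left side dominates $\int|\na V|^2$, because $r^{1-n/2}$ is subharmonic.
\end{proof}

Put $\mathcal P_x=r^n\Delta_xr^{2-n}$ and $\mathcal P_y=r^n\Delta_yr^{2-n}$. We shall use the ultrahyperbolic operator
\[\mathcal Q=(1+2\vartheta)\mathcal P_x-(1-2\vartheta)\mathcal P_y,\qquad\vartheta=\frac{\omega\cdot z}{1+|\omega|^2|z|^2}.\]
Let $H,\eta$ also denote the symbols of $H,\pd$, and put $\pi=H-\mathsf N\eta$. The principal part of $\mathcal Q$ is given by
\[\G=\pi\cdot\eta+\vartheta(|\pi|^2+|\eta|^2).\]
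We chose $\vartheta$ so that $\G(ds)=0$. Let $\Box$ be the operator associated with $\G$ and $d\mathfrak m$.

To organize the errors, give degree $0$ to $z,\eta$, degree $1$ to $H$, and degree $j$ to $r^{j-1}D^jr$. Degrees add under products and brackets. By Lemma~\ref{metric}, a coefficient of degree $j$ is $O(w^{\min\{j,3\}})$. Since $\eta\cdot\mathsf N\eta=(\omega\cdot z)|\eta|^2$, we have $\G=H\cdot\eta$ modulo degree $\ge3$. We also have
\[\sum_j[\pd_j,H_j]=(1-n)\,\omega\cdot\pd,\qquad\sum_j\pd_j(\mathsf N\pd)_j=(\omega\cdot z)\Delta_z+(2-n)\,\omega\cdot\pd .\]
These show that $\Box$ and $\mathcal Q$ both equal $\sum\pd_jH_j$ modulo degree $\ge3$. Consequently
\begin{equation}\label{boxq}
|(\Box-\mathcal Q)u|\ls w^2(|\D u|+|u|),\qquad|\D^j\Box s|\ls w^3 .
\end{equation}

Next, $\{H\cdot\eta,s\}=z\cdot H$. A direct computation gives the symbolic form of the Pestov identity,
\[\{H\cdot\eta,z\cdot H\}=|H|^2+|z\wedge\eta|^2\bigl(|\omega|^2-r\tr_\Pi D^2r\bigr),\qquad\Pi=\operatorname{span}(z,\eta).\]
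The last factor is at least $-r^2\tr_\Pi D^2\psi\ge w^3/8$. The rest of $\B_s$ has degree $\ge4$ and involves at most two derivatives of $r$. Therefore
\begin{equation}\label{pestov}
\B_s\ge\tfrac12|H|^2+\tfrac18w^3|z\wedge\eta|^2-Cw^4|\eta|^2 .
\end{equation}

We now define the weight. Fix a smooth $\Phi$ with $\Phi'>0$, $\Phi(-1)=-100$, $\Phi(0)=0$ and $\Phi(4)=1/4$. Given $t\in[3/4,3]$, put
\[d=m^{-\gamma},\qquad\varphi(s)=md\,\Phi((s-t)/d).\]
For $|s-t|\le4d$ we have $\varphi'\sim m$ and $|\varphi''|\ls m^{1+\gamma}$.

Cover $B_2$ by cells $B(x_j,r(x_j))$ whose fixed dilates have bounded overlap. Let $\delta_j$ be the integral of $a^p$ over the doubled cell. Put $\bar m=m/R$, where $R$ is a large constant chosen after $c_1$. Rescale each cell to $B_1$, and choose a cluster of frequency $\bar m$ there. If $\delta_j\le\bar m^{-5\gamma}$, use Lemma~\ref{light}. Otherwise call the cell \emph{heavy}, and use Lemma~\ref{heavy}. In both cases the mass is $O(\bar m\min\{\delta_j,\bar m^{-5\gamma}\})$.

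Let $g_j,\kappa_j,\kappa_j^*$ be the associated functions, composed with the rescaling. Let $\chi_j$ be a cutoff at scale $r(x_j)$ which equals one within distance $r(x_j)$ of the centers and of the doubled cell. Put
\[g=\sum\chi_jg_j,\qquad\fk=\sum\chi_j\kappa_j+R^{-1/2}mw^3,\qquad\fk^*=\sum\chi_j\kappa_j^*+R^{-1/2}mw^3 .\]
By \eqref{cellmass}, the terms in which a derivative of $g$ falls on $\chi_j$ are controlled by $R^{-1/2}mw^3$. Thus \eqref{gprop} holds for $g,\fk,\fk^*$, with $\bar m$ in place of $m$ and with $r^jD^j$ in place of $D^j$, except that the first inequality becomes
\begin{equation}\label{gtrace}
r^2\tr_\Pi D^2g\ge c\,\fk-CR^{-1/2}mw^3 .
\end{equation}
From \eqref{gmass} we obtain
\begin{equation}\label{gsmall}
|g|\ls m^{1-4\gamma},\qquad r^2|\na g|^2\ls m^{1-4\gamma}\fk,\qquad\fk\ls m^3w^3 .
\end{equation}
On the product space, $\fk$ will mean $\fk(x)+\fk(y)$. With $\sigma=r/m$, put
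\begin{gather*}
\fg=g(x)+g(y),\qquad\phi=\varphi(s)+\fg,\qquad\fa=r(a_\sigma(x)+a_\sigma(y)),\\
e(v)=|\D v|^2+m^2|v|^2,\qquad\mathcal N(v)=\int m|Hv|^2+(\fk+mw^3)e(v)\dm .
\end{gather*}

\begin{lemma}\label{two}
Let $u$ be smooth and supported where $|X|\le1$ and $|s-t|\le3d$. Put $v=e^\phi u$ and $\mathfrak b=\min\{1,m^{-1/2}(\fk+mw^3)\}$. For large $m$, and uniformly in $\lambda$,
\[\mathcal N(v)+m^2\|\fa v\|^2\ls\int e^{2\phi}\bigl(|\mathcal Qu|^2+\mathfrak b|\mathcal P_xu|^2+\mathfrak b|\mathcal P_yu|^2\bigr)\dm .\]
\end{lemma}

\begin{proof}
We may replace $\mathcal Q,\mathcal P_x,\mathcal P_y$ by $\Box,r^2\Delta_x,r^2\Delta_y$. By \eqref{boxq}, the error is $O(\int(w^4+\mathfrak b)e(v))=o(\mathcal N(v))$ as $m\to\infty$. Let $\mathcal F$ be the resulting right side. We use \eqref{comm}, in which
\[\B_\phi=\varphi'\B_s+\B_\fg+\varphi''\{\G,s\}^2 .\]

For the first term we use \eqref{pestov}. The form $|H|^2+|z\wedge\eta|^2$ is nonnegative and has a one-dimensional kernel, so its trace on each plane is $\gs r^2$. Multiply it by $mw^3$ and by the density of $d\mathfrak m$. Then apply Lemma~\ref{garding} in $\R^{2n}$, with $k^*=k$. Since $w$ is small, the first term contributes at least
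\[c\int m|Hv|^2+mw^3e(v)\dm-C\mathcal F .\]

In the coordinates $x,y$, the second term is
\[\B_\fg=4r^4\bigl((1+2\vartheta)^2D^2g(x)(\xi_x)+(1-2\vartheta)^2D^2g(y)(\xi_y)\bigr)+O(w|\D\fg|\,r^2|\xi|^2).\]
Here $|\D\fg|\ls\fk$. In view of \eqref{gtrace}, add and subtract $CR^{-1/2}mw^3r^{-2}I$ in each Hessian. Then apply Lemma~\ref{garding} in $x$ for fixed $y$, and in $y$ for fixed $x$, with weights given by $\fk$ and $\fk^*$. Its hypotheses follow from \eqref{gprop} and from $r^2|D_x^2\phi|\ls m^{1+\gamma}+\fk^*(x)$. Also $(\fk^*)^2/(m^2\fk)\ls\mathfrak b$. So the second term contributes at least
\[\int(c\,\fk-CR^{-1/2}mw^3)e(v)\dm-C\mathcal F .\]
For large $R$, the first two contributions add up to at least $c\mathcal N(v)-C\mathcal F$.

For the third term, $\G(ds)=0$ gives $|\G(ds,d\phi)|\ls|\D\fg|$ and $\Box\phi=\varphi'\Box s+\Box\fg$. In particular $|\Box\phi|^2\ls m^2(\fk+w^3)$. The definition of $\mathsf A$ gives
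\[m|\G(ds,dv)|\ls|\mathsf Av|+|\D\fg||\D v|+|\Box\phi||v| .\]
By \eqref{gsmall} and $|\varphi''|\ls m^{1+\gamma}$, the third term contributes $o(\|\mathsf Av\|^2+\mathcal N(v))$. Finally, $|\Box^2\phi|\ls m^2w^3+\bar m^2\fk$, which can be absorbed. This proves that $\mathcal N(v)\ls\mathcal F$.

It remains to estimate $ra_\sigma(x)v$; the term in $y$ is the same. On the cells which are not heavy, apply Lemma~\ref{light} to the function $V$ of Lemma~\ref{kato}, and sum using Lemma~\ref{large}. Since $r^2\le w^3$, the result is $O(m^{-2}\mathcal N(v))$. On a heavy cell, apply Lemma~\ref{heavy} for fixed $y$, with the union of the neighboring clusters. There $mw^3\gs m^{1-5\gamma}$ and $\mathfrak b=1$. So these cells contribute $O(m^{-2}(\mathcal N(v)+\mathcal F))$.
\end{proof}

\section{The singularity on the diagonal}\label{sdiag}

For a fixed large constant $C_*$, put
\[\mathcal K_\sigma(x)=\sigma^{-2}\|K\|_{L^2(\{(x',y'):\,|x'-x|<C_*\sigma,\ \sigma/C_*<|x'-y'|<C_*\sigma\})}.\]
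This is bounded when $K$ is the Newtonian kernel. In this section $K$ is a kernel on $B\times B$, off the diagonal, where $B$ is a ball centered at $0$. We assume that
\begin{equation}\label{known}
\mathcal K_\sigma\ls_\alpha\sigma^{-\alpha}\quad\text{locally uniformly on }B\setminus\Sigma,\text{ for every }\alpha>0 .
\end{equation}

\begin{lemma}\label{poly}
There is $M_0$ such that $\mathcal K_\sigma\ls\sigma^{-M_0}$ near $0$.
\end{lemma}

\begin{proof}
Magnify so that $B\supset B_{10}$ and $\epsilon$ is small. Choose $d_0$ with $\Sigma\cap\{x_n\ge-3d_0\}\subset B_{1/4}$, and let $\lambda\ge1/d_0$. Put
\[k=r^{n-2}K,\qquad\mathbf e=|Hk|^2+w^3(|\D k|^2+|k|^2).\]
If $1/3\le|X|\le3/2$, then either $X$ stays away from $\Sigma$, or $r(X)$ does not depend on $\lambda$. Also $r\ge e^{-C\lambda}$. By \eqref{known}, the integral of $|\D k|^2+|k|^2$ over this region is at most $E_0=e^{C\lambda}$. The function
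\[E(t)=E_0+\int_{|X|\le1/2,\ t\le s\le4}\mathbf e\dm\]
is finite and nonincreasing on $[1/2,4]$. We claim that, for $m\ge m_0$ and $3/4\le t\le3$,
\begin{equation}\label{three}
E(t)\le e^{md}E(t+d)+e^{-100md}E(t-4d),\qquad d=m^{-\gamma},
\end{equation}
where $m_0$ does not depend on $\lambda$.

Let $\theta(X)\in C_c^\infty(B_1)$ equal one on $B_{1/2}$. Let $\chi(s)$ equal one for $|s-t|\le2d$ and vanish for $|s-t|\ge3d$. Put $\tilde k=r^{n-2}\tilde K$, with smoothing scale $\sigma=r/m$. We apply Lemma~\ref{two} to $u=\theta\chi\tilde k$. Set
\begin{gather*}
I=m^2\int_{|X|\le1/2,\ |s-t|\le2d}e^{2\phi}\fa^2|k|^2\dm,\\
\mathcal R=e^{m^{1-3\gamma}}\bigl(e^{md/2}E(t+d)+e^{-200md}E(t-4d)\bigr).
\end{gather*}
By \eqref{gsmall}, the first factor in $\mathcal R$ dominates $e^{2\fg}$ times any power of $m$.

Consider either half of the region $3d/2\le|s-t|\le7d/2$, $|X|\le5/4$. Apply Lemma~\ref{kato} and Sobolev's inequality to a cutoff of $k$. This bounds $\int\fa^2|k|^2$ over that half by $E_0$ plus $\int\mathbf e$ over the corresponding half of $d\le|s-t|\le4d$. Hence \eqref{smooth2} gives
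\[\int_{\supp\theta\chi}e^{2\phi}\bigl(|\mathcal P_x\tilde k|^2+|\mathcal P_y\tilde k|^2+m^4|k-\tilde k|^2+m^2|\D(k-\tilde k)|^2\bigr)\dm\ls\epsilon^2I+\mathcal R .\]
On the supports of $d\theta$ and $d\chi$ the bound is $\mathcal R$ alone, even with extra powers of $m$. Since $\G(ds)=0$, we have
\[|[\mathcal Q,\chi]\tilde k|\ls m^\gamma(|H\tilde k|+w^2|\D\tilde k|+w^2|\tilde k|).\]
The commutators of $\chi$ with $\mathcal P_x$ and $\mathcal P_y$ come with the factor $\mathfrak b\ls m^3w^3$. So all of the commutators contribute $O(\mathcal R)$, and Lemma~\ref{two} gives
\[\mathcal N(v)+m^2\|\fa v\|^2\ls\epsilon^2I+\mathcal R .\]
Since $\fa\ls m$, it follows that $I\ls\epsilon^2I+\mathcal R$, so that $I\ls\mathcal R$. On $t\le s\le t+d$ we have $\varphi\ge0$. Thus $E(t)-E(t+d)\le e^{m^{1-3\gamma}}\mathcal R$, which implies \eqref{three}.

Call $(m,t)$ \emph{steep} if $E(t)\ge e^{2md}E(t+d)$. For such a pair, \eqref{three} gives $E(t-4d)\ge e^{99md}E(t)$. Put $d'=(2m)^{-\gamma}\ge4d/5$. Then one of the pairs $(2m,t-jd')$, $1\le j\le5$, is steep. Suppose that $(m_0,t)$ were steep for some $t\in[1,3]$. For large $m_0$ the steps sum to less than $1/4$, so we could repeat this forever. Since $md\to\infty$, that would contradict $E(1/2)<\infty$. We conclude that
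\[E(1)\le CE(3),\]
with $C$ independent of $\lambda$.

Now compare $\lambda$ with $\lambda-c$, for a small constant $c$. In the coordinates $(X,Z)$,
\[Hk=r^{n-1}\bigl(\na_X+\mathsf N\na_Z+(n-2)\na\psi\bigr)K,\]
where $\mathsf N$ is bilinear in $\na\psi$ and $Z$. By the last line of Lemma~\ref{metric}, the measures $\mathbf e\dm$ for the two parameters are comparable. Also the set $\{3\le s\le4\}$ for $\lambda$ lies in the set $\{1\le s\le4\}$ for $\lambda-c$. Therefore $E_\lambda(1)\le CE_{\lambda-c}(1)+e^{C\lambda}$, and so $E_\lambda(1)\le e^{C'\lambda}$. Near $0$ we have $e^{-C\lambda}\le r\le e^{-c\lambda}$ and $w^3\ge r^2$. The lemma follows.
\end{proof}

To lower the exponent we use the following property of the free equations. Write $\langle k\rangle_\rho$ for the $L^2$ average of $k$ over $\rho<|Z|<2\rho$.

\begin{lemma}\label{annulus}
There is $C_0$ with the following property. Given $R\ge4$ and $\delta>0$, there is $C$ such that
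\[\langle k\rangle_1\le C_0\langle k\rangle_R+\delta\|k\|+C|\xi|^{-1}\bigl(\|\xi\cdot\na k\|+\|(\Delta-\xi\cdot\xi)k\|\bigr)\]
for all $\xi\in\C^n\setminus\{0\}$ with $|\operatorname{Im}\xi|\le1/C$. The norms are those of $L^2(1/2<|Z|<4R)$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $C\to\infty$ and $\|k\|=1$. If $|\xi|\to\infty$, an energy estimate gives $k\to0$ locally, which is impossible. Otherwise a subsequence converges locally to a function with $\langle k\rangle_1\ge C_0\langle k\rangle_R+\delta$. The limit solves $\Delta k=|\xi|^2k$ and $e\cdot\na k=0$, where $\xi$ is real and $e\in\C^n$ is a unit vector.

If $\xi\ne0$, then $e$ is real, and $k$ is constant along segments which lead out to $|Z|=3R/2$. If $\xi=0$, expand $k$ in homogeneous harmonic functions. A term of negative degree has the form $P(\na)|Z|^{2-n}$ with $P$ harmonic. It is annihilated by $e\cdot\na$ only if the irreducible polynomial $\zeta\cdot\zeta$ divides $(e\cdot\zeta)P(\zeta)$, which forces $P=0$. So $k$ is harmonic in the whole ball. In both cases $\langle k\rangle_1\le\sup_{|Z|=3R/2}|k|$. As $|k|$ is subharmonic, this is at most $C_0\langle k\rangle_R$, a contradiction.
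\end{proof}

\begin{lemma}\label{sharp}
For every $\alpha>0$ there is a ball $B'$ centered at $0$ such that $\|\mathcal K_\sigma\|_{L^{2^*}(B')}\ls\sigma^{-\alpha}$.
\end{lemma}

\begin{proof}
Put $M_1=M_0+n+1$, and assume that $\alpha<1$. Magnify again, so that Lemma~\ref{poly} holds on $B_{10}$ and $\epsilon$ is small depending on $M_1$. Choose $d_0$ as before, and let $d_1$ be much smaller. Let $\theta\in C_c^\infty(B_1\cap\{X_n<d_1\})$ equal one near $\Sigma\cap\{X_n\ge-d_0\}$. With $x=X+Z$, $y=X-Z$ and $M\ge1$, put
\begin{gather*}
v=e^{MX_n}\theta(X)K,\qquad U(\sigma)=\bigl\langle\|\na_Xv\|_{L^2_X}\bigr\rangle_\sigma,\\
\Theta(\sigma)=e^{Md_1}\sigma^{2-n-\alpha/2}+e^{-Md_0}\sigma^{-M_1}.
\end{gather*}

Let $M\sigma$ be small, and define $\tilde v$ in the same way from $\tilde K$, with smoothing scale a small multiple of $\sigma$. We work where $|Z|\sim\sigma$, with norms in $L^2_X$ averaged over $Z$. By \eqref{smooth2}, the functions
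\[\na_X(v-\tilde v),\qquad\sigma(\na_X-Me_n)\cdot\na_Z\tilde v,\qquad\sigma\bigl(\Delta_Z+(\na_X-Me_n)^2\bigr)\tilde v\]
have norms $O(\epsilon\|(a(x)+a(y))v\|+\Theta(\sigma))$. The term $\Theta$ accounts for $\na\theta$, by \eqref{known} and Lemma~\ref{poly}. For fixed $Z$, Sobolev's inequality bounds $\|(a(x)+a(y))v\|$ by $\|\na_Xv\|$.

Take the Fourier transform in $X$, with variable $\xi'$, and rescale $Z$ by $\sigma$. Apply Lemma~\ref{annulus} with $\xi=\sigma(\xi'+iMe_n)$, multiply by $|\xi'|$, and use Plancherel's theorem. This gives
\[U(\sigma)\le C_0U(R\sigma)+(C_R\delta+C_{R,\delta}\epsilon)\sup_{\sigma/4\le\sigma'\le8R\sigma}U(\sigma')+C\Theta(\sigma).\]
We have $\Theta(R\sigma)\le\Theta(\sigma)/R$ and $\Theta(\sigma/4)\le4^{M_1}\Theta(\sigma)$. By Lemma~\ref{poly}, $U/\Theta$ is bounded for each fixed $M$, and it is $O(M^{M_1})$ when $\sigma\sim1/M$. Choose $R$, then $\delta$, then $\epsilon$, and take the supremum of $U/\Theta$. We obtain $U\ls M^{M_1}\Theta$.

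Finally take $M=(M_1/d_0)\log(1/\sigma)$. By Sobolev's inequality, on a small ball about $0$,
\[\bigl\langle\|K\|_{L^{2^*}_X}\bigr\rangle_\sigma\ls M^{M_1}e^{2Md_1}\sigma^{2-n-\alpha/2}\ls\sigma^{2-n-\alpha},\]
provided $d_1$ is small. Minkowski's inequality completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sproof}

Write $L_j=L_{A_j,q_j}$, and let $Q_j$ be its bilinear form. We take $L=L_2$ and $L'=L_1^t$. Let $K$ be a kernel on $B\times B$, off the diagonal. For a local solution $u$ of $L_1$, define
\[Tu(x)=\int K(x,y)L_1(\chi u)(y)\,dy,\]
where $\chi=1$ near $x$. This does not depend on $\chi$, because the rows of $K$ solve $L_1^t$. The function $Tu$ solves $L_2$. By \eqref{cut},
\begin{equation}\label{tbound}
[Tu]_{x,2\sigma}\ls\math�K_\sigma(x)[u]_{x,10\sigma}.
\end{equation}

\begin{lemma}\label{local}
Suppose that $\|\mathcal K_\sigma\|_{2^*}\ls\sigma^{-\alpha}$ locally on $B$, with $\alpha=\alpha(n)$ small. Suppose also that $T$ is multiplication by a gauge on some nonempty open subset. Then $T$ is multiplication by a gauge on $B$.
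\end{lemma}

\begin{proof}
All norms below are local. By Lemma~\ref{harm}(iii) there are matrix solutions $U_{x,\sigma}$ of $L_1$, measurable in $x$, with $[U_{x,\sigma}-I]_{x,10\sigma}\ls\sigma a_\sigma(x)$. Put $\Psi_\sigma(x)=\fint_{B(x,\sigma)}TU_{x,\sigma}$. By \eqref{tbound}, Lemma~\ref{harm}(ii) and the mean value property,
\[|\Psi_\sigma|\ls\mathcal K_\sigma,\qquad|\Psi_\sigma-\Psi_{\sigma/2}|\ls\sigma a(\mathcal K_\sigma+\mathcal K_{\sigma/2}).\]
The difference is thus $O(\sigma^{1-\alpha})$ in $L^2$ and $O(\sigma^{-\alpha})$ in $L^{2^*}$. So $\Psi_\sigma$ converges along dyadic $\sigma$ to some $\Psi$ in $L^s$, where $s$ is as close to $2^*$ as we wish. Let $u$ be a solution, with mean $u_\sigma(x)$ on $B(x,\sigma)$. Applying \eqref{tbound} to $u-U_{x,\sigma}u_\sigma(x)$ gives
\[\Bigl|\fint_{B(x,\sigma)}Tu-\Psi_\sigma u_\sigma\Bigr|\ls\sigma\mathcal K_\sigma\bigl([\na u]_{x,10\sigma}+a|u_\sigma|\bigr).\]
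The right side tends to zero in $L^1$. Hence $Tu=\Psi u$.

Next let $h(y)$ be $1$ or $(y_j-x_j)/\sigma$. We approximate $hI$ by a solution of $L_1$, multiply by $\Psi$, and use Lemma~\ref{harm} for $L_2$. This shows that $h\Psi$ differs from a harmonic function by $O(\sigma a(x)[\Psi]_{x,4\sigma})$ in $L^1$ average on $B(x,\sigma)$. Now test the identity
\[2\pd_j\Psi=\Delta((y_j-x_j)\Psi)-(y_j-x_j)\Delta\Psi\]
against the mollifier $\zeta_\sigma$. We get $|\na(\Psi*\zeta_\sigma)(x)|\ls a(x)[\Psi]_{x,4\sigma}$. Let $t>2$ be the exponent of Lemma~\ref{harm}. For $s$ close to $2^*$, the maximal theorem gives $\Psi\in W^{1,t'}$.

For a test function $\varphi$, consider
\[\mathcal E(v,\varphi)=Q_2(\Psi v,\varphi)-Q_1(v,\Psi^t\varphi).\]
It vanishes if $v$ solves $L_1$ near $\supp\varphi$. The principal terms cancel, so that
\[|\mathcal E(v,\varphi)|\le\int F_1(|\na v||\varphi|+|v||\na\varphi|)+F_0|v||\varphi|,\qquad F_1\in L^{t'},\quad F_0\in L^{10/9}.\]
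If $v$ is smooth, write $L_1v=\dv f$ with $f\in L^t$. Take a partition of unity $\chi_i$ subordinate to balls $B^i$ of radius $\sigma$, and let $f_i$ be the mean of $f$ on $B^i$. Put $v_i=L_1^{-1}\dv(1_{B^i}(f-f_i))$. Then $v-v_i$ is a solution on $B^i$, and
\[|\mathcal E(v,\varphi)|=\Bigl|\sum_i\mathcal E(v_i,\chi_i\varphi)\Bigr|\ls\Bigl(\sum_i\|f-f_i\|_{L^t(B^i)}^t\Bigr)^{1/t}\to0\]
as $\sigma\to0$. So $L_2(\Psi v)=\Psi L_1v$ for all smooth $v$. Commuting with $x_j$ gives the first equation in \eqref{gauge}.

That equation implies that $\log(1+|\Psi|)\in W^{1,n}$. By the John--Nirenberg inequality, $\Psi$ lies in every $L^s$ with $s<\infty$, and hence in $W^{1,s}$ for all $s<n$. Moreover $\na\det\Psi=i\tr(A_1-A_2)\det\Psi$. Thus the gradients of $\log(\delta+|\det\Psi|)$ are bounded in $L^n$ as $\delta\to0$. Since $\det\Psi$ is not identically zero, $\log|\det\Psi|\in W^{1,n}$. So $\Psi^{-1}$ has the same regularity as $\Psi$. Finally, $\Psi$ intertwines the covariant derivatives as well as the operators $L_j$, and therefore $q_2\Psi=\Psi q_1$.
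\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take a large ball containing $\overline\Omega$, and remove $\pd\Omega\setminus\Gamma$. Let $\tilde\Omega$ be the component containing $\Omega$, and put $\Omega_e=\tilde\Omega\setminus\overline\Omega$. Extend the coefficients by zero. The operators $L_j:H^1_0(\tilde\Omega)\to H^{-1}(\tilde\Omega)$ are compact perturbations of $-\Delta$. Fix two balls $W_0,W_1\Subset\Omega_e$ with disjoint closures.

By unique continuation, there are test functions $h_i$ and $f_i$ on $W_1$ which are biorthogonal to bases of $\ker L_1$ and $\ker L_1^t$ respectively. Put $Fu=\sum\langle u,h_i\rangle f_i$. Then $L_1+F$ is injective, and so it is invertible. Suppose that $(L_j+F)u$ is supported in $\Omega_e$. Since the boundary data agree, we can change $u$ inside $\Omega$ to obtain a solution of the other equation with the same right side. Together with unique continuation, this shows that $L_2+F$ is invertible too. It also shows that the inverses $G_j=(L_j+F)^{-1}$ satisfy $G_1f=G_2f$ on $\Omega_e$ whenever $f$ is supported in $\Omega_e$.

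Put $\Omega'=\tilde\Omega\setminus\overline{W_1}$. Restriction of solutions is Hilbert--Schmidt, so $G_j$ is given on $\Omega'\times\Omega'$, off the diagonal, by a kernel for $(L_j,L_j^t)$. Call a gauge on an open subset of $\Omega'$ \emph{matched} if
\[\Psi(x)G_1(x,y)=G_2(x,y)\qquad\text{for }y\in W_0 .\]
The identity is matched on $\Omega_e\cap\Omega'$. A gauge carries solutions of $L_1$ to solutions of $L_2$, by Lemma~\ref{harm}(i). So a gauge on a connected set is matched as soon as it is matched on some open subset.

Two matched gauges $\Psi,\Psi'$ agree where both are defined. Indeed, unique continuation in $y$ gives $(\Psi-\Psi')(x)G_1(x,y)=0$ for all $y\ne x$ in $\Omega'$. Since $\chi u=G_1L_1(\chi u)$, the difference $\Psi-\Psi'$ annihilates every local solution. By Lemma~\ref{harm}(iii), it vanishes at its Lebesgue points. Thus there is a largest matched gauge $\Psi$. Let $W$ be the component of its domain which contains $W_0$. By unique continuation,
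\[\Psi(x)G_1(x,y)=G_2(x,y)\Psi(y)\qquad\text{on }W\times W,\ x\ne y .\]

Suppose that $W\ne\Omega'$. Then some ball $B_*\subset W$ has a boundary point $x_*\in\pd W\cap\Omega'$. Define the mixed kernel by
\[K(x,y)=\begin{cases}\Psi(x)G_1(x,y),&x\in B_*,\\ G_2(x,y)\Psi(y),&y\in B_* .\end{cases}\]
The operator $G_1$ maps $L^{2n/(n+2)}$ to $L^{2^*}$, and $\Psi\in L^s_{\rm loc}$ for all $s<\infty$. Hence $\Psi G_1$ has $L^2$ norm $O(\sigma^{2-\alpha})$ between balls of radius $\sigma$, locally uniformly in $B_*$. For separated balls the same bound holds for the Hilbert--Schmidt norm. So $\mathcal K_\sigma\ls\sigma^{-\alpha}$ locally in $B_*$.

An inversion about the center of $B_*$, followed by a rigid motion, takes $x_*$ to $0$ and $B_*$ to the exterior of a ball $\Sigma$. We apply the Kelvin transform in both variables, use Lemmas~\ref{cont}, \ref{poly} and~\ref{sharp}, and transform back. The result is a kernel near $(x_*,x_*)$, off the diagonal, which satisfies the bound required in Lemma~\ref{local}. On $B_*$ we have $Tu=\Psi G_1L_1(\chi u)=\Psi u$. So Lemma~\ref{local} gives a gauge on a ball about $x_*$ which agrees with $\Psi$ on an open set. This gauge is matched, contrary to $x_*\in\pd W$.

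Therefore $W=\Omega'$. Since $\Psi=I$ on $\Omega_e\cap\Omega'$, its trace on $\Gamma$ is $I$. When $N=1$, \eqref{gauge} says that $A_1-A_2=-i\Psi^{-1}\na\Psi$ and $q_1=q_2$. The first identity gives $\curl A_1=\curl A_2$.
\end{proof}

\end{document}
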